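\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\ch}[1]{\operatorname{ch}[#1]}
\DeclareMathOperator{\qdim}{qdim}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On Quantum Dimensions of Vertex Operator Algebras in the Absence of Modularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
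\maketitle

\begin{abstract}
The quantum dimension of a module over a vertex operator algebra is the limit of its character divided by the vacuum character. We determine such limits without modular transformations or character formulae. Let $A$ be a self-dual vertex operator algebra of CFT type with $\log\dim A_n=O(\sqrt n)$, let $G$ be a compact Lie group of automorphisms and let $\cC$ be a finite tensor category of $A$-modules. We prove that the $A^G$-modules obtained from $\cC$ have quantum dimensions, and that these are Frobenius--Perron dimensions. In particular, the multiplicity space in $A$ of an irreducible representation $E$ of $G$ has quantum dimension $\dim E$. Neither algebra is assumed to be rational, $C_2$-cofinite or unitary. For infinite tensor categories we prove a sharp lower bound. The proofs rest on three inequalities between characters, which come from counting zeros and poles of correlation functions in large tensor powers of $A$.
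\end{abstract}

\section{Introduction}

A character records only the dimensions of weight spaces, while fusion is defined through intertwining operators. Quantum dimensions are the simplest link between the two. This paper explains why the link survives when there is no action of the modular group to account for it.

\subsection{Quantum dimensions of rational vertex operator algebras}

For a module $M$ over a vertex operator algebra $V$ put
\begin{equation}\label{eq:qdim}
\ch{M}=\sum_h\dim M_h\,q^h,\qquad q=e^{-t},\qquad
\qdim_V[M]=\lim_{t\to0^+}\frac{\ch{M}}{\ch{V}}.
\end{equation}
Suppose that $V$ is self-dual, rational and $C_2$-cofinite, and that one simple module has lower conformal weight than all others. Modular invariance \cite{Z} then turns the limit into a quotient of $S$-matrix entries, and the Verlinde formula \cite{Hu1} identifies it with the Frobenius--Perron dimension of $M$; see \cite{DV,DJX,AEM}. Dong, Jiao and Xu \cite{DJX} used quantum dimensions to develop a Galois theory for finite automorphism groups of rational algebras. They also expected the limit \eqref{eq:qdim} to exist far beyond that setting.

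\subsection{Non-$C_2$-cofinite vertex operator algebras}

The fixed points of an infinite compact group have infinitely many simple modules, so they are never $C_2$-cofinite. A basic example is the singlet algebra $\mathcal M(p)$, the $U(1)$-orbifold of the triplet algebra, whose atypical characters involve false theta functions. Creutzig and Milas \cite{CM} and Creutzig, Milas and Wood \cite{CMW} regularised these characters, found their modular-type transformations, and observed that the resulting quantum dimensions multiply according to the fusion rules. Unregularised limits were studied by Bringmann and Milas \cite{BM}. All of this starts from explicit character formulae. For quasi-lisse algebras, asymptotics of the kind proposed by Kac and Wakimoto \cite{KW} follow from modular differential equations \cite{AEM}, but this does not identify the leading coefficients.

In unitary quantum field theory the corresponding statements are the Kac--Wakimoto formula \cite{Lo} and the equidistribution of charges at high temperature \cite{HO,Ma,KLO}. The arguments given for them use modular invariance or Hilbert space methods. A general non-unitary vertex operator algebra offers neither.

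\subsection{Quantum dimensions and fusion}

Let $A$ be a self-dual vertex operator algebra of CFT type whose character converges. Our results are as follows; the conventions on modules are in Section \ref{sec:setting}.
\begin{itemize}
\item[(a)] Suppose $\log\dim A_n=O(\sqrt n)$, as is true for every strongly finitely generated $A$. Let $G$ be a compact Lie group of automorphisms and $\cC$ a finite tensor category of $A$-modules. Then
\[
\qdim_{A^G}[N^G]=\FP(N)
\]
for every $G$-equivariant module $N$ in $\cC$ (Theorem \ref{thm:main}). So these limits exist and define a homomorphism from the Grothendieck ring of equivariant modules, which has infinite rank if $G$ is infinite.
\item[(b)] In particular, write $A=\bigoplus_E E\otimes A_E$ with $E$ running over the irreducible representations of $G$. Then $\qdim_{A^G}[A_E]=\dim E$ (Theorem \ref{thm:orbifold}). No hypothesis on the representation theory of $A$ or of $A^G$ is needed here.
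\item[(c)] Let $M$ be a simple object in any rigid vertex tensor category of $A$-modules, finite or not. Then for all $n$ (Theorem \ref{thm:lower})
\[
\liminf_{t\to0^+}\frac{\ch{M}}{\ch{A}}\ \geq\ \bigl(\dim\End_A(M^{\boxtimes n})\bigr)^{1/2n}.
\]
\item[(d)] Every nonzero module has $\liminf\ch{M}/\ch{A}\geq1$, and the limit of $t\log\ch{A}$ exists, possibly as $+\infty$ (Theorem \ref{thm:growth}).
\end{itemize}
We do not prove an upper bound matching (c) for arbitrary infinite categories; see Remark \ref{rem:open}.

\subsection{Heights and tensor powers}

The height of a vector $\eta\in N$ with respect to $w\in M$ is the largest amount by which the field of $w$ lowers the weight of $\eta$. A dimension count shows that most vectors have small height unless $M\boxtimes N$ is large. On the other hand, a correlation function cannot have more zeros than poles, and this prevents too many vectors from having small height. Comparing the two statements gives inequalities between characters, at first with poor constants. Applying them to $A^{\otimes p}$ and letting $p\to\infty$ removes the constants.

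The last step is the familiar tensor power trick, and the pairing of a dimension count with a zero estimate is borrowed from transcendence theory. Proposition \ref{prop:cover} places fields at roots of unity, as in the construction of permutation twisted modules \cite{BDM}.

\subsection{Summary of Results}

Section \ref{sec:setting} fixes the setting. Section \ref{sec:heights} proves three lemmas on heights. Section \ref{sec:ineq} contains the character inequalities, which hold for every $0<q<1$ (Propositions \ref{prop:convex} and \ref{prop:cover}, and Theorem \ref{thm:product}). Section \ref{sec:qdim} deduces (a)--(d). Section \ref{sec:examples} returns to the singlet algebra.

\section{Vertex operator algebras and their modules}\label{sec:setting}

Throughout, $A=\bigoplus_{n\geq0}A_n$ is a vertex operator algebra with $A_0=\C\vac$ which is isomorphic to its contragredient. Then $A$ is simple and $L_1A_1=0$ \cite{Li}. A compact Lie group $G$, possibly trivial, acts faithfully and continuously on $A$ by automorphisms. Every irreducible representation of $G$ occurs in $A$ \cite{DLM}. The pair $(A^{\otimes p},G^p)$ satisfies the same assumptions.

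For $v\in A_m$ we write $Y(v,x)=\sum_nv_{(n)}x^{-n-1}$ and
\[
v(x)=x^mY(v,x)=\sum_nv_nx^{-n},
\]
so that $v_n$ lowers weights by $n$. For $a,b\in A_m$ the function $Y(a,x)b$ has a pole of order at most $2m$. Define $B(a,b)$ by $a_{(2m-1)}b=B(a,b)\vac$.

\begin{lemma}\label{lem:B}
The pairing $B$ on $A_m$ is $G$-invariant and nondegenerate.
\end{lemma}
\begin{proof}
Invariance is clear, as is the case $m=0$. Let $Q_h=A_h\cap\ker L_1$. Since $L_1A_1=0$, we have $A_m=\bigoplus_{h=1}^mL_{-1}^{m-h}Q_h$ for $m\geq1$. The invariant form makes $L_1$ and $L_{-1}$ adjoint, so it is nondegenerate on each $Q_h$. For $u\in Q_h$ and $v\in Q_{h'}$,
\[
(\vac,Y(u,x)v)=(-1)^h(u,v)x^{-2h},
\]
which is zero unless $h=h'$. By differentiating we see that the summands of $A_m$ are orthogonal for $B$, and that on each of them $B$ is a nonzero multiple of the form on $Q_h$.
\end{proof}

\subsection{Modules and characters}

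By a \emph{module} we mean a grading-restricted generalised module $M=\bigoplus_hM_h$ of finite length, with real weights, whose character converges for $0<q<1$. We assume that $A$ is a module in this sense. Homogeneous vectors are generalised eigenvectors of $L_0$. The weights of a module lie in finitely many cosets of $\mathbb Z$, and the nilpotent part of $L_0$ has finite order.

For a graded space $S$ let $S_{\leq\Delta}$ be the sum of its weight spaces of weight at most $\Delta$. Then
\begin{equation}\label{eq:integral}
\ch{S}=t\int_{\mathbb R}\dim S_{\leq\Delta}\;q^\Delta\,d\Delta.
\end{equation}

An \emph{equivariant module} is a module with a continuous action of $G$ such that $gY(a,x)g^{-1}=Y(ga,x)$. We put
\[
Z(N)=Z_t(N)=\ch{N^G}.
\]
This is additive on exact sequences. If $E$ is a finite-dimensional representation of $G$, then $E\otimes N$ is again equivariant.

We shall use the following fact several times. If $\Theta$ is a continuous real function on $G$ with $|\Theta|\leq\Theta(1)$, then
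\begin{equation}\label{eq:laplace}
\Bigl(\int_G\Theta(g)^n\,dg\Bigr)^{1/n}\longrightarrow\Theta(1)\qquad(n\to\infty,\ n\text{ even}).
\end{equation}
In particular $(\dim(E^{\otimes n})^G)^{1/n}\to\dim E$ along even $n$ whenever $E$ has a real character.

\subsection{Tensor products}

A \emph{vertex tensor category} is a full subcategory $\cC$ of modules with the tensor structure of Huang, Lepowsky and Zhang \cite{HLZ}. We require it to contain $A$ and to be closed under finite sums, subquotients, contragredients and twisting by $G$. We use the following two properties of this structure.
\begin{itemize}
\item[(T1)] There is a universal logarithmic intertwining operator $\cY$ of type $\binom{M\boxtimes N}{M\ N}$. For $M=A$ it is the module structure of $N$.
\item[(T2)] Let $a\in M_1$, $b\in M_2$, $\eta\in N$ and $z>0$, and put $X=M_1\boxtimes(M_2\boxtimes N)$. The series
\[
\cY(a,zx)\cY(b,z)\eta,\qquad \cY(b,z)\cY(a,zx)\eta,\qquad \cY\bigl(\cY(a,zx-z)b,z\bigr)\eta
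\]
converge absolutely in each weight space for $|x|>1$, $0<|x|<1$ and $0<|x-1|<1$ respectively. After their targets are identified with $X$ by the associativity and braiding isomorphisms, they are expansions of one multivalued holomorphic function on $\C\setminus\{0,1\}$. Its monodromy is given by automorphisms of $X$ that do not depend on $a,b,\eta,z$.
\end{itemize}
The finite direct sums of copies of $A$ always form such a category. If $A$ is $C_2$-cofinite, then so do all its grading-restricted generalised modules \cite{Mi,Hu2}, and this category is rigid and finite \cite{McR}. Infinite examples come from $C_1$-cofinite modules \cite{CMY,Hu3,McR}.

Put $[M,Y]=(M\boxtimes Y')'$. The symmetry of intertwining operators under contragredients gives
\begin{equation}\label{eq:adj}
\Hom_A(X,[M,Y])\cong\Hom_A(M\boxtimes X,Y).
\end{equation}
The identity of $[M,Y]$ corresponds to an intertwining operator $\cI$ of type $\binom{Y}{M\ [M,Y]}$. Tensor products and contragredients of equivariant modules are equivariant. By the universal property, $\cY$, $\cI$ and all canonical isomorphisms then commute with $G$.

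\begin{lemma}\label{lem:inj}
If $w$ generates $M$, then $y\mapsto\cI(w,1)y$ is an injective map from $[M,Y]$ to $\prod_hY_h$.
\end{lemma}
\begin{proof}
Suppose that $\cI(u,1)y=0$, and let $v\in A$ and $\theta\in Y'$. The rational function $\langle\theta,Y(v,x)\cI(u,1)y\rangle$ has expansion zero at infinity. Its expansions at $1$ and $0$ therefore vanish too, so
\[
\cI(v_{(n)}u,1)y=0=\cI(u,1)v_{(n)}y\qquad\text{for all }n.
\]
Hence if $\cI(w,1)y=0$, then $\cI$ vanishes on $M\otimes X$, where $X$ is the submodule generated by $y$. By \eqref{eq:adj} the inclusion of $X$ is the zero map.
\end{proof}

\section{Heights}\label{sec:heights}

We write $\cY$ also for the tensor power $\cY^{\otimes p}$, which maps $M^{\otimes p}\otimes N^{\otimes p}$ to series with coefficients in $(M\boxtimes N)^{\otimes p}$. Tensor powers are graded by total weight.

\begin{definition}
Let $w\in M^{\otimes p}$, and let $\eta\in N^{\otimes p}$ be homogeneous of weight $\Delta$. For real $k$ we write $\hgt_w(\eta)\leq k$ if all coefficients of $\cY(w,x)\eta$, including those of the logarithmic terms, lie in weights $\geq\Delta-k$.
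\end{definition}

The condition is linear in $w$. By naturality of $\cY$, it persists when $w$ is replaced by its image under a tensor product of module maps. For homogeneous $v\in A^{\otimes p}$ it says that $v_n\eta=0$ for all $n>k$.

The first lemma says that most vectors have small height.

\begin{lemma}\label{lem:most}
Let $M,N\in\cC$ be equivariant, let $w\in M^G$ be homogeneous and fix $q$. There is a polynomial $P$, positive on the positive integers, with the following property. For all $p$ and $k$, the span $S$ of the homogeneous $\eta\in(N^G)^{\otimes p}$ with $\hgt_{w^{\otimes p}}(\eta)\leq k$ satisfies
\[
Z(N)^p-\ch{S}\leq P(p)\,q^k\,Z(M\boxtimes N)^p.
\]
\end{lemma}
\begin{proof}
The powers of $\log x$ in $\cY$ are bounded by some $J$, because the nilpotent parts of $L_0$ have finite order. So $S_\Delta$ is the kernel of a linear map from the weight $\Delta$ space of $(N^G)^{\otimes p}$ to $Jp+1$ copies of
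\[
\bigoplus_{h<\Delta-k}\bigl(((M\boxtimes N)^G)^{\otimes p}\bigr)_h.
\]
Multiply the resulting bound on the codimension by $q^\Delta$ and sum. The weights $\Delta$ lie in at most $(p+1)^c$ cosets of $\mathbb Z$, for some $c$. For fixed $h$, the sum of $q^\Delta$ over $\Delta>h+k$ is therefore at most $(p+1)^cq^{h+k}/(1-q)$.
\end{proof}

The second lemma says that vectors of small height produce many other vectors. It does not involve $\cC$, and we will apply it to $(A^{\otimes p},G^p)$ as well as to $(A,G)$.

\begin{lemma}\label{lem:source}
Let $N$ be an equivariant module. Let $W,W^\vee\subset A_m$ be $G$-stable subspaces such that $B\colon W\times W^\vee\to\C$ is perfect. Let $S\subset N$ be a graded $G$-stable subspace with $v_nS=0$ for all $v\in W$ and $n>k$. Then
\[
\ch{(W^\vee\otimes S)^G}\leq q^{-k-2m}Z(N).
\]
\end{lemma}
\begin{proof}
Consider the equivariant map $W^\vee\otimes S_{\leq\Delta}\to N_{\leq\Delta+k+2m}$ which sends $u\otimes\eta$ to the truncation of $Y(u,1)\eta$. By \eqref{eq:integral} it suffices to show that this map is injective for every $\Delta$.

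Let $\sum_\alpha u^\alpha\otimes\eta_\alpha$ lie in its kernel. For $v\in W$ and homogeneous $\theta\in N'$ of weight at most $\Delta$, consider
\[
F(x)=\sum_\alpha\langle\theta,v(x)Y(u^\alpha,1)\eta_\alpha\rangle.
\]
This is a rational function with poles at most at $0$, $1$ and $\infty$ \cite{FHL}.
\begin{itemize}
\item At $\infty$ only powers $x^{-n}$ with $n>k+2m$ occur, since $\sum_\alpha Y(u^\alpha,1)\eta_\alpha$ has no components of weight $\leq\Delta+k+2m$.
\item At $0$ the expansion is $\sum_{\alpha,n}x^{-n}\langle\theta,Y(u^\alpha,1)v_n\eta_\alpha\rangle$, and only $n\leq k$ occur.
\item At $1$ the pole has order at most $2m$, and the coefficient of $(x-1)^{-2m}$ is $\sum_\alpha B(v,u^\alpha)\langle\theta,\eta_\alpha\rangle$.
\end{itemize}
The three orders of vanishing have positive sum, so $F=0$. The last coefficient thus vanishes for all $v$ and $\theta$, whence $\sum_\alpha u^\alpha\otimes\eta_\alpha=0$.
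\end{proof}

The third lemma says that heights add under operator products. It is essential that the error grows only linearly with $p$.

\begin{lemma}\label{lem:add}
For $M_1,M_2,N\in\cC$ there is a constant $C$ with the following property. Let $a\in M_1^{\otimes p}$, $b\in M_2^{\otimes p}$ and $\eta\in N^{\otimes p}$ be homogeneous, with $\hgt_a(\eta)\leq k_1$ and $\hgt_b(\eta)\leq k_2$. Then every coefficient $y$ of $\cY(a,x)b$ satisfies
\[
\hgt_y(\eta)\leq k_1+k_2+\wt a+\wt b+Cp.
\]
\end{lemma}
\begin{proof}
Let $X$ be as in (T2). The algebra $R=\End_A(X)$ is finite-dimensional. Let $\Delta=\wt\eta$, and fix $z>0$ and a homogeneous $\theta\in(X^{\otimes p})'$ of weight $\Delta'$. Define a multivalued function $F$ with values in $(R^*)^{\otimes p}$ by
\[
F(x)(f)=\langle\theta,f\,\cY(a,zx)\cY(b,z)\eta\rangle,\qquad f\in R^{\otimes p}.
\]
By (T2) its monodromy is $\sigma^{\otimes p}$, where $\sigma$ is a representation of $\pi_1(\C\setminus\{0,1\})$ on $R^*$ depending only on $M_1,M_2,N$. Let $h_0$ be a lower bound for the weights of $M_1\boxtimes M_2$. The three expansions in (T2) show that, up to powers of logarithms, $F$ vanishes to order at least
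\[
\Delta-\Delta'+\wt a-k_2\ \text{ at }\infty,\qquad -k_1-\wt a\ \text{ at }0,\qquad ph_0-\wt a-\wt b\ \text{ at }1.
\]

The Riemann--Hilbert problem with regular singularities is always solvable \cite{De}. That is, there is a multivalued holomorphic function $\Phi$ on $\C\setminus\{0,1\}$ with values in $GL(R^*)$ and monodromy $\sigma$, such that $\Phi^{\pm1}$ grow at most polynomially in sectors at $0$, $1$ and $\infty$. Choose $C_0$ strictly larger than the three growth exponents of $\Phi^{-1}$.

The function $(\Phi^{-1})^{\otimes p}F$ is single-valued, hence rational, and its three orders of vanishing have sum at least
\[
\Delta-\Delta'-k_1-k_2-\wt a-\wt b-Cp,\qquad C=3C_0-h_0.
\]
If this number is positive, then $F=0$, and every coefficient of its expansion at $x=1$ vanishes. So $\cY(y,z)\eta$ has no component of weight $\Delta'$. As this holds for all $z>0$, the same is true of each logarithmic coefficient separately.
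\end{proof}

\section{Character inequalities}\label{sec:ineq}

\subsection{Convexity}

\begin{prop}\label{prop:convex}
Let $E$ be an irreducible representation of $G$ occurring in $A_m$, and let $N$ be an equivariant module. Then for all $0<q<1$,
\[
Z(N)\,Z(E\otimes E\otimes N)\geq q^{2m}Z(E\otimes N)^2.
\]
In particular $Z(N)>0$ whenever $N\neq0$.
\end{prop}
\begin{proof}
Write $Z_j=Z(E^{\otimes j}\otimes N)$. Choose a copy $W^\vee$ of $E$ in $A_m$. By Lemma \ref{lem:B} there is a $G$-stable $W\subset A_m$ perfectly paired with it. For an integer $k$, let $S\subset N$ be the joint kernel of the $v_n$ with $v\in W$ and $n>k$.

For each $n$, the modes $v_n$ define an equivariant map $N\to W^*\otimes N\cong E\otimes N$ which lowers weights by $n$. So $(E\otimes S)^G$ is the joint kernel of maps $(E\otimes N)^G\to(E\otimes E\otimes N)^G$, one for each $n>k$. Together with Lemma \ref{lem:source}, this gives
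\[
Z_0\geq q^{k+2m}\ch{(E\otimes S)^G}\geq q^{k+2m}\Bigl(Z_1-\frac{q^{k+1}}{1-q}Z_2\Bigr).
\]
We may assume $Z_1>0$. Then $Z_2>0$, as we see by letting $k\to-\infty$. Choose $k$ with $q^{k+1}Z_2\leq\frac12(1-q)Z_1<q^kZ_2$. We obtain
\[
Z_0Z_2\geq\tfrac14(1-q)\,q^{2m}Z_1^2.
\]
Now apply this to $A^{\otimes p}$, $G^p$, $E^{\otimes p}$ and $N^{\otimes p}$. Each $Z_j$ is replaced by $Z_j^p$, and $m$ by $pm$. Taking $p$-th roots and letting $p\to\infty$ proves the inequality. Finally, if $N\neq0$, then $Z(E\otimes N)>0$ for some irreducible $E$, and so $Z(N)>0$.
\end{proof}

\begin{remark}
The inequality is sharp. For the lattice algebra of $\sqrt{2m}\,\mathbb Z$ with $G=U(1)$, the sector of charge $n$ has character $q^{mn^2}\prod_{j\geq1}(1-q^j)^{-1}$, and equality holds.
\end{remark}

\subsection{Change of temperature}

\begin{prop}\label{prop:cover}
Let $N\neq0$ be an equivariant module and $h$ the lowest weight of $N^G$. For $r\geq1$ let $D=(A^{\otimes r})^G$, where $G$ acts diagonally. Then for all $t>0$,
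\[
\tr_De^{-tL_0}\leq e^{th/r}Z_{t/r}(N).
\]
\end{prop}
\begin{proof}
Let $\zeta=e^{2\pi i/r}$. For $a=a^1\otimes\dots\otimes a^r$ put
\[
a(y)=a^1(\zeta y)\,a^2(\zeta^2y)\cdots a^r(\zeta^ry)=\sum_na_ny^{-n},
\]
where matrix elements are defined by evaluating the rational correlation functions of \cite{FHL}. Extend this linearly to $A^{\otimes r}$. The operator $a_n$ lowers weights by $n$, and it commutes with $G$ if $a\in D$.

Choose invariant vectors $w\in N_h$ and $w'\in N'_h$ with $\langle w',w\rangle=1$. For $a,b\in D$ the function $F(y)=\langle w',a(y)b(1)w\rangle$ is rational. Its expansions are
\[
\sum_{n\geq0}\langle w',a_nb_{-n}w\rangle y^{-n}\quad(|y|>1),\qquad
\sum_{n\geq0}\langle w',b_na_{-n}w\rangle y^{n}\quad(|y|<1).
\]
Indeed, such expansions hold when the points in each group are radially ordered, and their coefficients continue analytically to the roots of unity. Negative $n$ do not occur because $h$ is the lowest weight of $N^G$.

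The poles of $F$ lie at the $r$-th roots of unity. At each of these, every factor of $a$ meets exactly one factor of $b$, so for homogeneous $a,b$ the pole has order at most $\wt a+\wt b$. If $\wt a=\wt b=e$, then the coefficient of $(y-1)^{-2e}$ is $B(a,b)$, where $B$ is the pairing of $A^{\otimes r}$.

Let $\Delta\geq0$ be an integer. Suppose that $b\in D_{\leq\Delta}$ satisfies
\[
b_{-n}w=0\quad\text{and}\quad w'\circ b_n|_{N^G}=0\qquad\text{for }0\leq n\leq r\Delta.
\]
For every $a\in D_{\leq\Delta}$, the function $F$ then has more than $2r\Delta$ zeros at $0$ and $\infty$ together, and at most $2r\Delta$ poles. So $F=0$. If $b\neq0$, let $b^{\rm top}\in D_e$ be its component of highest weight. By Lemma \ref{lem:B} there is $a\in D_e$ with $B(a,b^{\rm top})\neq0$, and then $F\neq0$. Hence $b=0$. Counting the conditions imposed on $b$ gives
\[
\dim D_{\leq\Delta}\leq2\dim N^G_{\leq h+r\Delta}.
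\]
This persists for real $\Delta$, so \eqref{eq:integral} gives the proposition with an extra factor $2$. Applying that bound to $A^{\otimes p}$, $G^p$ and $N^{\otimes p}$ replaces $2$ by $2^{1/p}$. Now let $p\to\infty$.
\end{proof}

\subsection{Fusion}

\begin{thm}\label{thm:product}
Let $\cC$ be a vertex tensor category. Let $N\neq0$ be an equivariant module in $\cC$, and let $M_1,\dots,M_n$ be simple equivariant modules in $\cC$. Put
\[
\ell=\dim\Hom_A(M_n\boxtimes\dots\boxtimes M_1,A)^G.
\]
There is a constant $C$ such that for all $0<q<1$,
\[
\prod_{j=1}^n\frac{Z(M_j\boxtimes N)}{Z(N)}\geq q^C\,\ell.
\]
\end{thm}
\begin{proof}
By Proposition \ref{prop:convex} we can choose nonzero homogeneous vectors $w_j\in M_j^G$. The submodule generated by $w_j$ is $G$-stable, so it is all of $M_j$. We will build from the $w_j$ an $\ell$-dimensional subspace of $A^G$ whose heights are controlled by theirs.

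\emph{Step 1: construction of the subspace.} Put $Y_n=A$ and $Y_{j-1}=[M_j,Y_j]$. Let $\cI_j$ be the canonical intertwining operator of type $\binom{Y_j}{M_j\ Y_{j-1}}$. By \eqref{eq:adj}, the space
\[
W_0=\{f(\vac)\mid f\in\Hom_A(A,Y_0)^G\}\subset Y_0^G
\]
has dimension $\ell$. Inductively, let $W_j\subset Y_j^G$ be spanned by the lowest nonzero homogeneous components of the vectors $\cI_j(w_j,1)y$, for $0\neq y\in W_{j-1}$. Passing to lowest components preserves the dimension of a subspace. So by Lemma \ref{lem:inj}, each $W_j$ is a graded space of dimension $\ell$. Choose an integer $m\geq0$ which bounds from above the weights of all $w_j$ and $W_j$.

\emph{Step 2: heights.} Fix $p$ and real numbers $k_1,\dots,k_n$. Let $S\subset(N^G)^{\otimes p}$ be spanned by the homogeneous $\eta$ with $\hgt_{w_j^{\otimes p}}(\eta)\leq k_j$ for all $j$. We claim that there are constants $C_j$, independent of $p$ and of the $k_i$, such that
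\begin{equation}\label{eq:claim}
\hgt_y(\eta)\leq k_1+\dots+k_j+C_jp\qquad\text{for }y\in W_j^{\otimes p}\text{ and homogeneous }\eta\in S.
\end{equation}
The space $W_0^{\otimes p}$ is spanned by images of the vacuum under tensor products of module maps, so we may take $C_0=0$.

For $j\geq1$, the space $W_j^{\otimes p}$ is spanned by tensor products of lowest components. Such a product is the lowest component of $\cI_j^{\otimes p}(w_j^{\otimes p},1)y$ for some $y\in W_{j-1}^{\otimes p}$. It is therefore a sum of coefficients of series $\cI_j^{\otimes p}(w_j^{\otimes p},x)b$ with $b\in W_{j-1}^{\otimes p}$ homogeneous. By (T1), $\cI_j$ is $\cY$ followed by a module map. Since $\wt w_j^{\otimes p}+\wt b\leq2mp$, Lemma \ref{lem:add} gives \eqref{eq:claim} for $j$ from \eqref{eq:claim} for $j-1$.

\emph{Step 3: counting.} The space $W_n^{\otimes p}\subset(A^G)^{\otimes p}$ has a homogeneous component $W$ of weight at most $mp$ and of dimension at least $\ell^p/(mp+1)$. By Lemma \ref{lem:B} it is perfectly paired with some $W^\vee\subset(A^G)^{\otimes p}$. Lemma \ref{lem:source} for $(A^{\otimes p},G^p)$ and \eqref{eq:claim} give
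\begin{equation}\label{eq:count}
\frac{\ell^p}{mp+1}\,\ch{S}\leq q^{-(k_1+\dots+k_n)-Cp}\,Z(N)^p,\qquad C=C_n+2m.
\end{equation}

Now fix $q$. Put $\rho_j=Z(M_j\boxtimes N)/Z(N)$, and let $P$ be a polynomial for which Lemma \ref{lem:most} holds for every $w_j$. If $P(p)q^{k_j}\rho_j^p\leq1/2n$ for all $j$, then $\ch{S}\geq\frac12Z(N)^p$. If some $\rho_j$ is zero, we may let $k_j\to-\infty$ in \eqref{eq:count}, and so $\ell=0$. Otherwise choose the $k_j$ so that equality holds. Then \eqref{eq:count} becomes
\[
\ell^p\leq2(mp+1)\bigl(2nP(p)\bigr)^n\,q^{-Cp}\,(\rho_1\cdots\rho_n)^p.
\]
Take $p$-th roots and let $p\to\infty$.
\end{proof}

For an equivariant module $M\in\cC$ define
\[
d_G(M)=\sup_{n\geq1}\bigl(\dim\Hom_A(M^{\boxtimes n},A)^G\bigr)^{1/n}.
\]

\begin{cor}\label{cor:d}
Let $M$ and $N\neq0$ be equivariant modules in $\cC$, with $M$ semisimple as an $A$-module. Then
\[
\liminf_{t\to0^+}\frac{Z(M\boxtimes N)}{Z(N)}\geq d_G(M).
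\]
\end{cor}
\begin{proof}
Averaging projections over $G$ shows that $M$ is a direct sum of simple equivariant modules. Apply Theorem \ref{thm:product} to every $n$-tuple of summands, add the resulting inequalities and let $t\to0^+$.
\end{proof}

\section{Quantum Dimensions}\label{sec:qdim}

\subsection{Lower bounds and growth}

Define
\[
\gamma=\sup_{t>0}\ t\log\ch{A}\in[0,\infty].
\]
We say that $A$ has \emph{finite growth} if $\gamma<\infty$. This holds when $\log\dim A_n=O(\sqrt n)$. It therefore holds for strongly finitely generated algebras and their subalgebras, and in particular for $C_2$-cofinite algebras \cite{GN}.

\begin{thm}\label{thm:growth}
\begin{itemize}
\item[(i)] If $M\neq0$ is a module with lowest weight $h$, then $\ch{M}\geq q^h\ch{A}$ for all $0<q<1$.
\item[(ii)] If $N\neq0$ is an equivariant module, then $\liminf_{t\to0^+}t\log Z(N)\geq\gamma$. In particular, $t\log\ch{A}$ and $t\log\ch{A^G}$ both tend to $\gamma$.
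\end{itemize}
\end{thm}
\begin{proof}
Part (i) is Proposition \ref{prop:cover} with $r=1$ and $G$ trivial.

For (ii), fix $t_0>0$ and put $\Theta(g)=\tr_Age^{-t_0L_0}$. This function is continuous, and it is real because each $A_m$ is a self-dual representation. For small $t$, let $r$ be the largest even integer with $t\leq t_0/r$. Let $h$ be the lowest weight of $N^G$. The function $e^{th}Z_t(N)$ is non-increasing in $t$, so Proposition \ref{prop:cover} gives
\[
e^{th}Z_t(N)\geq e^{t_0h/r}Z_{t_0/r}(N)\geq\int_G\Theta(g)^r\,dg.
\]
As $t\to0^+$ we have $rt\to t_0$. By \eqref{eq:laplace}, the lower limit in question is at least $t_0\log\Theta(1)$. Now take the supremum over $t_0$. The last assertion follows because $\ch{A^G}\leq\ch{A}\leq e^{\gamma/t}$.
\end{proof}

In the terminology of \cite{KW,AEM}, the number $6\gamma/\pi^2$ is the asymptotic growth of $A$. Part (ii) shows that it is always defined, whether or not $A$ has a full asymptotic datum.

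\begin{thm}\label{thm:lower}
Let $M$ be a simple object of a rigid vertex tensor category. Then for all $n\geq1$,
\[
\liminf_{t\to0^+}\frac{\ch{M}}{\ch{A}}\geq\bigl(\dim\End_A(M^{\boxtimes n})\bigr)^{1/2n}.
\]
\end{thm}
\begin{proof}
Apply Theorem \ref{thm:product} with $G$ trivial and $N=A$ to $n$ copies of $M$ and $n$ copies of $M'$. We have $\ch{M'}=\ch{M}$, and by rigidity $\ell=\dim\End_A(M^{\boxtimes n})$.
\end{proof}

\subsection{Representations of compact groups}

\begin{thm}\label{thm:orbifold}
Suppose that $A$ has finite growth. Let $N\neq0$ be an equivariant module in a vertex tensor category, and suppose that $\limsup_{t\to0^+}t\log\ch{N}\leq\gamma$. Then for every finite-dimensional representation $E$ of $G$,
\[
\lim_{t\to0^+}\frac{Z(E\otimes N)}{Z(N)}=\dim E.
\]
In particular, if $A=\bigoplus_EE\otimes A_E$ is the isotypic decomposition, then $\qdim_{A^G}[A_E]=\dim E$.
\end{thm}
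\begin{proof}
We may assume that $E$ is irreducible, and that it occurs in $A_m$. Put $a_n=\log Z(E^{\otimes n}\otimes N)$. Proposition \ref{prop:convex} gives $a_{n+1}-a_n\geq a_n-a_{n-1}-2mt$, and hence
\[
a_n-a_0\geq n(a_1-a_0)-mtn^2.
\]
Trivially $Z(E^{\otimes n}\otimes N)\leq(\dim E)^n\ch{N}$. Therefore
\[
a_1-a_0\leq\log\dim E+\frac1n\log\frac{\ch{N}}{Z(N)}+mtn.
\]
By Theorem \ref{thm:growth}(ii) and the hypothesis on $N$, we have $\log(\ch{N}/Z(N))=o(1/t)$. Take $n=\lceil\delta/t\rceil$, let $t\to0^+$, and then let $\delta\to0$. This shows that
\begin{equation}\label{eq:upper}
\limsup_{t\to0^+}\frac{Z(E\otimes N)}{Z(N)}\leq\dim E.
\end{equation}

Next let $M=(E\oplus E^*)\otimes A$. By \eqref{eq:laplace}, $d_G(M)=2\dim E$. So Corollary \ref{cor:d} gives
\[
\liminf_{t\to0^+}\frac{Z(E\otimes N)+Z(E^*\otimes N)}{Z(N)}\geq2\dim E.
\]
Together with \eqref{eq:upper} for $E$ and for $E^*$, this proves the limit formula.

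For the last assertion, take $N=A$ in the category of sums of copies of $A$, and note that $A_E=(E^*\otimes A)^G$.
\end{proof}

\subsection{Frobenius--Perron dimensions}

Recall that a finite tensor category is rigid, has finitely many simple objects and has enough projectives. We use the following standard facts \cite[Chapters 4 and 6]{EGNO}. Tensor subcategories are again finite. Projective objects are injective and form a tensor ideal. For any two simple objects $L$ and $L'$, there is a simple $X$ such that $L'$ is a composition factor of $X\boxtimes L$.

\begin{thm}\label{thm:main}
Let $\cC$ be a vertex tensor category which is a finite tensor category. If $G$ is nontrivial, suppose that $A$ has finite growth. Then for every equivariant module $N$ in $\cC$ the quantum dimension of $N^G$ exists, and
\[
\qdim_{A^G}[N^G]=\FP(N).
\]
In particular, $N\mapsto\qdim_{A^G}[N^G]$ is a ring homomorphism on the Grothendieck ring of equivariant modules in $\cC$.
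\end{thm}
\begin{proof}
For an open subgroup $H\subset G$ write $Z^H(N)=\ch{N^H}$. We prove the theorem under the assumption that
\begin{equation}\label{eq:star}
Z^H(E\otimes N)\sim\dim E\cdot Z^H(N)\qquad(t\to0^+)
\end{equation}
for all such $H$, all representations $E$ of $H$ and all $H$-equivariant $N\in\cC$. This suffices. If $G$ is trivial, then \eqref{eq:star} is obvious. The theorem for the trivial group gives $\ch{N}\sim\FP(N)\ch{A}$, and Theorem \ref{thm:orbifold} then yields \eqref{eq:star} for general $G$.

\emph{Step 1: a generator.} A simple equivariant module is semisimple over $A$, since its socle is $G$-stable. Let $\cD\subset\cC$ be the tensor subcategory generated by the simple equivariant modules, and let $L_1,\dots,L_s$ be its simple objects. By additivity we may assume that $N\in\cD$.

Each $L_i$ is a composition factor of an equivariant module, so it occurs in a simple one. Hence there is an equivariant module $M$, semisimple over $A$ and equivariantly isomorphic to $M'$, which contains every $L_i$. It generates $\cD$. The matrix
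\[
T_{ij}=[M\boxtimes L_i:L_j]
\]
has strictly positive entries. Its Perron--Frobenius eigenvalue is $\lambda=\FP(M)$, with eigenvector $(\FP L_j)_j$.

The group $G$ acts continuously on the finite-dimensional algebra $\End_A(M)$. So some open subgroup $H$ preserves each isotypic component $M_i\cong\C^{m_i}\otimes L_i$ of $M$. For $G$-equivariant $N$, \eqref{eq:star} gives
\[
Z^H(N)=Z^G(\C[G/H]\otimes N)\sim[G:H]\,Z^G(N).
\]
It is therefore enough to show that $Z^H(N)/Z^H(A)\to\FP(N)$.

\emph{Step 2: reduction to finitely many functions.} Put $z_i=Z^H(M_i)/m_i$. Let $N\in\cD$ be a simple $H$-equivariant module. As $H$ fixes the isomorphism class of each $L_i$, we have $N\cong\C^n\otimes L_i$ for some $n$ and $i$. Exchanging the factors $\C^{m_i}$ and $\C^n$ gives an $H$-equivariant isomorphism
\[
\End_A(M_i)\otimes N\cong\Hom_A(M_i,N)\otimes M_i.
\]
So \eqref{eq:star} yields $Z^H(N)\sim nz_i$. By additivity,
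\begin{equation}\label{eq:lin}
Z^H(N)\sim\sum_i[N:L_i]\,z_i\qquad\text{for every $H$-equivariant }N\in\cD.
\end{equation}

\emph{Step 3: $d_H(M)\geq\lambda$.} Let $P$ be the projective cover of $A$ in $\cD$. Since $M$ generates $\cD$ and contains $A$, the object $P$ is a subquotient of a sum of copies of some $M^{\boxtimes j}$. Being projective, injective and indecomposable, it is a direct summand of $M^{\boxtimes j}$. The projective object $P\boxtimes M^{\boxtimes n}$ contains $P$ with multiplicity
\[
c_n=\dim\Hom_A(P\boxtimes M^{\boxtimes n},A)=\dim\Hom_A(P,M^{\boxtimes n})=[M^{\boxtimes n}:A],
\]
and $c_n^{1/n}\to\lambda$ by the Perron--Frobenius theorem.

Put $X=M^{\boxtimes(n+j)}$, and let $\Sigma$ be the quotient of $\End_A(X)$ by its radical. Then $\dim\Sigma\geq c_n^2$. The trace form of $\Sigma$ is nondegenerate and $H$-invariant, so $\Sigma$ has a real character as a representation of $H$. By rigidity and complete reducibility, $\Sigma$ is a subrepresentation of $\Hom_A(X\boxtimes X,A)$.

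As $A$ is simple, the corresponding map $X\boxtimes X\to\Sigma^*\otimes A$ is surjective. Its tensor powers are surjective too, so $\Sigma^{\otimes i}$ embeds in $\Hom_A(X^{\boxtimes2i},A)$ for every $i$. Now \eqref{eq:laplace} gives
\[
d_H(M)^{2(n+j)}\geq\dim\Sigma\geq c_n^2.
\]
Letting $n\to\infty$ proves the claim.

\emph{Step 4: conclusion.} Let $\phi$ be any limit point of the vector $(z_i/\sum_jz_j)_i$ as $t\to0^+$. Apply Corollary \ref{cor:d} for the group $H$ to $M$ and $N=M_i$. By \eqref{eq:lin} and Step 3,
\[
\sum_jT_{ij}\phi_j\geq\lambda\phi_i\qquad\text{for all }i.
\]
Pairing with the strictly positive left eigenvector of $T$ shows that all these inequalities are equalities. So $\phi$ is the normalised Perron--Frobenius eigenvector, whichever limit point was chosen. Hence $z_i/z_j\to\FP(L_i)/\FP(L_j)$, and \eqref{eq:lin} finishes the proof.
\end{proof}

\section{Singlet algebras and other orbifolds}\label{sec:examples}

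\begin{cor}\label{cor:c2}
Suppose that $A$ is $C_2$-cofinite. Let $L$ be a simple $A$-module with a compatible continuous projective action of an open subgroup $H\subset G$. Write $L=\bigoplus_EE\otimes L_E$, where $E$ runs over the irreducible projective representations of $H$ occurring in $L$. Then
\[
\qdim_{A^G}[L_E]=[G:H]\cdot\dim E\cdot\FP(L).
\]
\end{cor}
\begin{proof}
The module $E^*\otimes L$ is $H$-equivariant, with invariants $L_E$. Apply Theorem \ref{thm:main} to it, using the category of all $A$-modules. By Theorem \ref{thm:orbifold} we have $\ch{A^H}\sim[G:H]\ch{A^G}$.
\end{proof}

Take for $A$ the triplet algebra $\mathcal W(p)$ \cite{AM} and let $G=U(1)$, so that $A^G=\mathcal M(p)$. The simple triplet modules $X_s^\pm$ have Frobenius--Perron dimension $s$, by the fusion rules of \cite{TW}. Their weight spaces for $G$ are the atypical singlet modules $M_{r,s}$. Corollary \ref{cor:c2} gives $\qdim[M_{r,s}]=s$. This is the value as $\epsilon\to0$ of the regularised quantum dimension of \cite{CM,CMW}, obtained here without false theta functions. The same argument applies to the torus orbifold of any self-dual $C_2$-cofinite algebra of CFT type, in any rank.

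Theorem \ref{thm:orbifold} also applies where no finiteness holds at all. For example, let $A$ be the simple affine vertex operator algebra of a simple Lie algebra at any non-critical level $k\neq0$. Taking for $G$ a maximal torus of the compact adjoint group, we find that the characters of any two weight spaces of $A$ are asymptotically equal. Taking the whole compact adjoint group, we find that the characters of the multiplicity spaces are asymptotically proportional to the dimensions of the corresponding representations.

\begin{remark}\label{rem:open}
The bound of Theorem \ref{thm:lower} is sharp. For instance, for the $(1,2)$ module of the Virasoro algebra at generic central charge the limit is $2$, and the endomorphism algebras of its tensor powers have Catalan dimensions. We expect that, for algebras of finite growth, the supremum over $n$ of the right-hand side equals $\qdim_A[M]$ in every rigid category of $C_1$-cofinite modules. The upper bounds proved here need the category to be finite, or to arise from a finite one through a compact group. Self-duality is also used throughout, so the non-simple singlet algebras $\mathcal M(p_+,p_-)$ of \cite{CMW} are not covered.
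\end{remark}

\begin{thebibliography}{EGNO}

\bibitem[AM]{AM} D. Adamovi\'c and A. Milas, On the triplet vertex algebra $\mathcal W(p)$, Adv. Math. 217 (2008).

\bibitem[AEM]{AEM} T. Arakawa, J. van Ekeren and A. Moreau, Singularities of nilpotent Slodowy slices and collapsing levels of $W$-algebras, arXiv:2102.13462.

\bibitem[BDM]{BDM} K. Barron, C. Dong and G. Mason, Twisted sectors for tensor product vertex operator algebras associated to permutation groups, Comm. Math. Phys. 227 (2002).

\bibitem[BM]{BM} K. Bringmann and A. Milas, $W$-algebras, false theta functions and quantum modular forms, I, Int. Math. Res. Not. (2015).

\bibitem[CMY]{CMY} T. Creutzig, R. McRae and J. Yang, On ribbon categories for singlet vertex algebras, Comm. Math. Phys. 387 (2021).

\bibitem[CM]{CM} T. Creutzig and A. Milas, False theta functions and the Verlinde formula, Adv. Math. 262 (2014).

\bibitem[CMW]{CMW} T. Creutzig, A. Milas and S. Wood, On regularised quantum dimensions of the singlet vertex operator algebra and false theta functions, arXiv:1411.3282.

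\bibitem[De]{De} P. Deligne, \'Equations diff\'erentielles \`a points singuliers r\'eguliers, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[DV]{DV} R. Dijkgraaf and E. Verlinde, Modular invariance and the fusion algebra, Nucl. Phys. B Proc. Suppl. 5 (1988).

\bibitem[DJX]{DJX} C. Dong, X. Jiao and F. Xu, Quantum dimensions and quantum Galois theory, Trans. Amer. Math. Soc. 365 (2013).

\bibitem[DLM]{DLM} C. Dong, H. Li and G. Mason, Compact automorphism groups of vertex operator algebras, Int. Math. Res. Not. (1996).

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, Tensor Categories, Amer. Math. Soc., 2015.

\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, Mem. Amer. Math. Soc. 104 (1993).

\bibitem[GN]{GN} M. Gaberdiel and A. Neitzke, Rationality, quasirationality and finite $W$-algebras, Comm. Math. Phys. 238 (2003).

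\bibitem[HO]{HO} D. Harlow and H. Ooguri, A universal formula for the density of states in theories with finite-group symmetry, arXiv:2109.03838.

\bibitem[Hu1]{Hu1} Y.-Z. Huang, Vertex operator algebras and the Verlinde conjecture, Commun. Contemp. Math. 10 (2008).

\bibitem[Hu2]{Hu2} Y.-Z. Huang, Cofiniteness conditions, projective covers and the logarithmic tensor product theory, J. Pure Appl. Algebra 213 (2009).

\bibitem[Hu3]{Hu3} Y.-Z. Huang, $C_1$-cofiniteness and vertex algebraic tensor categories, preprint (2025).

\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor category theory, I--VIII, arXiv:1012.4193 and sequels.

\bibitem[KW]{KW} V. Kac and M. Wakimoto, Modular invariant representations of infinite-dimensional Lie algebras and superalgebras, Proc. Natl. Acad. Sci. USA 85 (1988).

\bibitem[KLO]{KLO} M. J. Kang, J. Lee and H. Ooguri, A universal formula for the density of states with continuous symmetry, arXiv:2206.14814.

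\bibitem[Li]{Li} H. Li, Symmetric invariant bilinear forms on vertex operator algebras, J. Pure Appl. Algebra 96 (1994).

\bibitem[Lo]{Lo} R. Longo, An analogue of the Kac--Wakimoto formula and black hole conditional entropy, Comm. Math. Phys. 186 (1997).

\bibitem[Ma]{Ma} J. M. Mag\'an, Proof of the universal density of charged states in QFT, arXiv:2111.02418.

\bibitem[McR]{McR} R. McRae, Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras, arXiv:2611.17732.

\bibitem[Mi]{Mi} M. Miyamoto, Modular invariance of vertex operator algebras satisfying $C_2$-cofiniteness, Duke Math. J. 122 (2004).

\bibitem[TW]{TW} A. Tsuchiya and S. Wood, The tensor structure on the representation category of the $\mathcal W_p$ triplet algebra, J. Phys. A 46 (2013).

\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras, J. Amer. Math. Soc. 9 (1996).

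\end{thebibliography}

\end{document}
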